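\documentclass[leqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\inj}{\mathrm{inj}}
\newcommand{\conj}{\mathrm{conj}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\sn}{\mathrm{sn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Odd-dimensional $0.248$-pinched manifolds]
{Injectivity radius estimate and sphere theorem for odd-dimensional
$0.248$-pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Klingenberg's injectivity radius estimate and the topological sphere theorem
are shown to hold in all odd dimensions with the pinching constant $0.248$.
The constant of Abresch and Meyer was $0.2499995\ldots$.
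\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

This paper lowers the pinching constant in the injectivity radius estimate
and in the sphere theorem for odd-dimensional manifolds.

We use the following notation.
Manifolds are smooth and connected.
For a Riemannian manifold $M$ we write $K$ for the sectional curvature,
$\inj(M)$ for the injectivity radius and $\conj(M)$ for the conjugate radius.
If $K\leq 1$, then $\conj(M)\geq \pi$.
A \emph{loop} is a rectifiable closed curve, and $L(\gamma)$ is the length of $\gamma$.
Homotopies of loops are free.

We prove two theorems.

\begin{theorem}\label{theorem: injectivity radius}
Let $M$ be a complete simply connected Riemannian manifold of odd dimension
$n\geq 3$ with $0.248\leq K\leq 1$. Then
\[ \inj(M)=\conj(M)\geq \pi .\]
Moreover, for every $A>0$, every loop of length $<A$ can be contracted to a point
through loops of length $<A$.
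\end{theorem}

\begin{theorem}\label{theorem: sphere}
Under the same assumptions, $M$ is homeomorphic to $S^n$.
\end{theorem}

In even dimensions the injectivity radius estimate requires only $0<K\leq 1$
\cite{Klingenberg-even}.
In odd dimensions some pinching is necessary, by an example of Berger
(see \cite{AM-survey}).

\begin{example}\label{example: Berger}
Shrink the Hopf circles of the unit sphere $S^{2k+1}$ by a factor $t<1$.
The sectional curvatures then fill the interval $[t^2,4-3t^2]$.
After rescaling to $\max K=1$, the Hopf circles are closed geodesics of length
\[ 2\pi t\sqrt{4-3t^2}. \]
This is less than $2\pi$ exactly when $\min K<1/9$.
\end{example}

The estimate $\inj(M)\geq\pi$ in odd dimensions was proved for $K>1/4$ by
Klingenberg \cite{Klingenberg-odd}, and for $K\geq 1/4$ by
Cheeger--Gromoll \cite{Cheeger-Gromoll} and Klingenberg--Sakai \cite{Klingenberg-Sakai}.
Abresch and Meyer obtained $\inj(M)=\conj(M)$ \cite{AM-injectivity} and the
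odd-dimensional sphere theorem \cite{AM-sphere} for
\[ \tfrac14\,(1+10^{-6})^{-2}\leq K\leq 1 .\]
As far as we know, this constant has not been improved since.
It is the one quoted in the recent preprint \cite{collapse-1}, where it is shown
(see also \cite{collapse-2}) that for a small pinching constant there is no
lower bound on $\inj(M)$ even on a fixed manifold.
Our constant is about $4000$ times as far from $1/4$.
We do not determine the optimal constant, and we do not expect $0.248$ to be sharp.
For the inequality $\inj(M)\geq \pi$, the optimal constant is now known to lie
in $[1/9,\,0.248]$.

Several ideas below come from earlier work.
Lifting short homotopies by the exponential map goes back to Klingenberg.
Abresch and Meyer used such lifts to control the rotation of parallel transport,
and they introduced Jacobi field estimates which mix the two curvature bounds.
The reduction of the sphere theorem to a ``horseshoe inequality'' is due to Berger
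and to Abresch--Meyer (see \cite{AM-sphere,AM-survey}).

The new point is to follow the smallest radius of a tangent ball to which a loop lifts.
Synge's parity argument, applied in a ball with concave boundary, shows that
loops with radius between $\pi/2$ and $7\pi/10$ have length at least $2\pi$.
A concavity estimate improves this bound at the middle radius $3\pi/5$,
and the improvement is a barrier which short homotopies cannot cross.
A related concavity estimate gives the horseshoe inequality.

\section{Preliminaries: Loops in tangent balls}\label{section: preliminaries}

From now on $M$ is as in Theorem \ref{theorem: injectivity radius}.
It is compact by Myers' theorem. Set
\[ \delta:=0.248,\quad s:=\sqrt{\delta}=0.497995\ldots,\quad
   \sn(t):=\frac{\sin st}{s}. \]

For $p\in M$ let $B_p\subset T_pM$ be the open ball of radius $\pi$, with the metric
pulled back by $\exp_p$.
Let $r$ be the distance from the origin, and set $D_p:=\{r\leq 7\pi/10\}\subset B_p$.
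Let $S$ be the Hessian of $r$, regarded as an operator on $(\nabla r)^\perp$.
By Hessian comparison,
\begin{equation}\label{eq: Hessian}
  l(r)\leq S\leq u(r),\qquad l(r):=\cot r,\quad u(r):=s\cot sr .
\end{equation}
A normal Jacobi field $Y$ along a ray which vanishes at the origin satisfies $Y'=SY$.
Hence $|Y|/\sin r$ is non-decreasing, and the map
\begin{equation}\label{eq: map to sphere}
  B_p\to S^n,\quad r\xi\mapsto (\cos r,\ \xi\sin r)\qquad (|\xi|=1)
\end{equation}
to the unit sphere does not increase lengths.

We have $a\cot ar=1/r-\sum_{j\geq 1}c_ja^{2j}r^{2j-1}$ with $c_j>0$. Thus
\begin{equation}\label{eq: monotonicity}
  \frac{a\cot ar-b\cot br}{r}\ \text{ is positive and increasing on $(0,\pi)$}
  \quad (0<a<b\leq 1).
\end{equation}
Since $u(7\pi/10)-l(7\pi/10)=0.983\ldots<2s$, this gives
\begin{equation}\label{eq: small oscillation}
  (u-l)^2/4<\delta \qquad (0<r\leq 7\pi/10).
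\end{equation}

For a loop $\gamma$ in $M$, a \emph{closed lift at $p$} is a loop $\tilde\gamma$ in $B_p$
with $\exp_p\circ\tilde\gamma=\gamma$. We define
\[ \rad(\gamma):=\inf\{\max r\circ\tilde\gamma\mid p\in M,\
   \text{$\tilde\gamma$ is a closed lift of $\gamma$ at $p$}\}, \]
and we set $\rad(\gamma):=\pi$ if there is no closed lift.

The map $v\mapsto (p,\exp_pv)$ $(v\in T_pM)$ is a local diffeomorphism from
$\{v\in TM\mid |v|<\conj(M)\}$ to $M\times M$.
By the Gauss lemma, if $p$ and $\exp_p v$ move along paths of lengths $d_0$ and $d_1$,
then $|v|$ changes by at most $d_0+d_1$.
So paths and homotopies can be lifted as long as this bound keeps $|v|$ below $\conj(M)$.
In particular, if every track $\tau\mapsto\gamma_\tau(t)$ of a homotopy
$\gamma_\tau$ $(0\leq \tau\leq 1)$ has length at most $d$, then
\begin{equation}\label{eq: Lipschitz}
  |\rad(\gamma_0)-\rad(\gamma_1)|\leq d .
\end{equation}
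Hence $\rad$ is continuous in the uniform topology.
If $\rad(\gamma)<\pi$, then the infimum is attained, by the Arzel\`a--Ascoli theorem.

\begin{lemma}\label{lemma: hemisphere}
If $\rad(\gamma)=\pi/2$, then $L(\gamma)\geq 2\pi$.
\end{lemma}

\begin{proof}
Take a closed lift $\tilde\gamma$ at a point $p$ with $\max r\circ\tilde\gamma=\pi/2$.
Let $\Xi\neq\emptyset$ be the set of unit vectors $\xi\in T_pM$ such that
$\tilde\gamma$ passes through $(\pi/2)\xi$.

Suppose $L(\gamma)<2\pi$.
The image of $\tilde\gamma$ under (\ref{eq: map to sphere}) is a spherical loop of
length $<2\pi$, and such a loop lies in an open hemisphere \cite{Horn}.
It contains $(0,\xi)$ for all $\xi\in \Xi$.
So there is $v\in T_pM$ with $\ip{v}{\xi}>0$ for all $\xi\in\Xi$.
Move $p$ with velocity $v$ and continue the lift, keeping $\gamma$ fixed.
At the point $(\pi/2)\xi$ the derivative of $r$ is $-\ip{v}{\xi}<0$.
Hence $\max r\circ\tilde\gamma$ becomes smaller than $\pi/2$, a contradiction.
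\end{proof}

The next lemma is the only place in the proof of Theorem \ref{theorem: injectivity radius}
where the parity of $n$ is used.

\begin{lemma}\label{lemma: contraction}
Every loop of length $<A$ in $D_p$ can be contracted to a point through loops of
length $<A$ in $D_p$.
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be a path component of the space of loops of length $<A$ in $D_p$,
with the uniform topology.
It is invariant under monotone reparametrization.
The set $D_p$ is convex in the vector space $T_pM$.
If two Lipschitz loops $\alpha$ and $\beta$ in $D_p$ are $\varepsilon$-close, then
\[ L((1-\tau)\alpha+\tau\beta)\leq (1+O(\varepsilon))\max (L(\alpha),L(\beta))
   \quad (0\leq\tau\leq 1). \]
Therefore a uniform limit of a minimizing sequence of constant speed loops in
$\mathcal{C}$ belongs to $\mathcal{C}$.
So $\mathcal{C}$ contains a shortest loop $c$.
We assume that $c$ is not constant and derive a contradiction.

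Parametrize $c$ by arc length and set $T:=c'$.
The curve $c$ is locally shortest in $D_p$, a Riemannian manifold with smooth boundary.
Such a curve is of class $C^{1,1}$, it is a geodesic off the boundary, and its
acceleration $T'$ is normal to the boundary at almost every contact time \cite{ABB}.
At the contact times $(r\circ c)'=0$, and hence $(r\circ c)''=0$ at almost all of them.
Thus
\begin{equation}\label{eq: acceleration}
  T'=0 \ \text{ off $\partial D_p$},\qquad
  T'=-\ip{ST}{T}\nabla r\ \text{ a.e. on $\partial D_p$}.
\end{equation}
The curve $c$ avoids the origin and is nowhere tangent to a ray, since otherwise it would
follow a diameter and meet $\partial D_p$ orthogonally.
Let $N$ be the unit vector in the direction of $T-\ip{T}{\nabla r}\nabla r$.

The orthogonal complement of $\mathrm{span}(T,\nabla r)$ is an oriented bundle of odd rank
$n-2$ along $c$. The holonomy of its induced connection has a fixed vector.
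So there is a periodic Lipschitz unit field $E$ along $c$ with
\[ E\perp T,\quad E\perp\nabla r,\quad E'\in\mathrm{span}(T,\nabla r). \]
We have $\ip{E'}{T}=0$ by (\ref{eq: acceleration}), and
$\ip{E'}{\nabla r}=-\ip{T}{N}\ip{SN}{E}$. It follows that $|E'|=|\ip{SN}{E}|$.

Move each point $c(t)$ with initial velocity $E(t)$ along a geodesic of the level
sphere of $r$ through $c(t)$.
This variation stays in $D_p$, and its initial acceleration is $-\ip{SE}{E}\nabla r$.
The first variation of the length is zero. The second variation is
\[ \int \Bigl(\ip{SN}{E}^2+\ip{SE}{E}\ip{\nabla r}{T'}-K(T,E)\Bigr)dt. \]
Let $\mu_1,\mu_2\in[l,u]$ be the eigenvalues of the form $\ip{S\,\cdot}{\cdot}$ on
$\mathrm{span}(N,E)$.
Off the boundary the sum of the first two terms is $\ip{SN}{E}^2$.
On the boundary $N=T$, and the sum is $-\mu_1\mu_2$ almost everywhere.
In both cases it is at most $(\mu_1-\mu_2)^2/4$, which is less than $\delta$ by
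(\ref{eq: small oscillation}).
So the second variation is negative. This contradicts the choice of $c$.
\end{proof}

\begin{lemma}\label{lemma: length bound}
Let $c$ be a loop in $D_p$ with $\rad(\exp_p\circ c)\geq\pi/2$. Then $L(c)\geq 2\pi$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lemma: contraction} contracts $\exp_p\circ c$ through loops of
length $<2\pi$. By continuity one of them has $\rad=\pi/2$.
This is impossible by Lemma \ref{lemma: hemisphere}.
\end{proof}

We also need a concavity estimate for Jacobi fields whose derivative is not
proportional to the field.

\begin{lemma}\label{lemma: Jacobi}
Let $0<\theta\leq\pi/10$ and $|x|\leq 0.26$, and set $m:=xs\cot s\theta$.
Let $Y(t)$ $(|t|\leq\theta)$ be a normal Jacobi field along a unit speed geodesic. Then
\[ \frac12\left(\frac{|Y(\theta)|^2}{1+x}+\frac{|Y(-\theta)|^2}{1-x}\right)
   \leq \cos^2(s\theta)\,|Y(0)|^2
   +\frac{1.04\,\sn(\theta)^2}{1-x^2}\,|Y'(0)-mY(0)|^2 .\]
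\end{lemma}

\begin{proof}
Write the Jacobi equation as $Y''=-(\delta+R)Y$, where $0\leq R\leq e:=1-\delta$.
Set
\[ w(t):=\cos st+m\,\sn(t),\quad W:=wY'-w'Y,\quad f:=|Y|^2/w .\]
We have $w>0$ on $[-\theta,\theta]$, $w(\pm\theta)=(1\pm x)\cos s\theta$,
$W(0)=Y'(0)-mY(0)$ and $W'=-wRY$.
Differentiating twice and using $\ip{RY}{Y}\geq |RY|^2/e$, we get
\begin{equation}\label{eq: differential inequality}
  f''+\delta f=\frac{2|W|^2}{w^3}-\frac{2\ip{RY}{Y}}{w}
  \leq\frac{2}{w^3}\left(|W|^2-\frac{|W'|^2}{e}\right).
\end{equation}

On $[0,\theta)$ set
\[ \phi(t):=\frac{\sn(\theta-t)}{w(t)^3},\qquad
   \Phi(t):=\int_t^\theta\phi=\frac{\sn(\theta-t)^2}{2w(t)^2w(\theta)} .\]
Since $w(t)\leq\max(1,1+x)$,
\[ \frac{\Phi}{\phi}=\frac{\sn(\theta-t)\,w(t)}{2w(\theta)}
   \leq\frac{\theta}{2(1-|x|)\cos s\theta}\leq 0.22 .\]
So $k:=1.04$ satisfies $1+ek^2(\Phi/\phi)^2\leq k$. Hence
\[ (k\Phi|W|^2)'\leq -k\phi|W|^2+\frac{\phi|W'|^2}{e}+\frac{ek^2\Phi^2}{\phi}|W|^2
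   \leq-\phi\left(|W|^2-\frac{|W'|^2}{e}\right). \]
Multiply (\ref{eq: differential inequality}) by $\sn(\theta-t)$ and integrate over
$[0,\theta]$. By the last inequality the result is
\[ f(\theta)-f(0)\cos s\theta-f'(0)\,\sn(\theta)\leq 2k\Phi(0)|W(0)|^2
   =\frac{k\,\sn(\theta)^2}{w(\theta)}|W(0)|^2 .\]
The same argument with $(t,x)$ replaced by $(-t,-x)$ gives
\[ f(-\theta)-f(0)\cos s\theta+f'(0)\,\sn(\theta)
   \leq\frac{k\,\sn(\theta)^2}{w(-\theta)}|W(0)|^2 .\]
Add these two inequalities and multiply by $\frac12\cos s\theta$.
\end{proof}

\section{Proof of Theorem \ref{theorem: injectivity radius}}
\label{section: proof of injectivity radius}

Set $L_0:=2\pi\cdot 2664/2653$.
Since $(2653/2664)^2<0.992=4\delta$, we have $L_0>\pi/s$.
The barrier mentioned in Section \ref{section: introduction} is the following.

\begin{lemma}\label{lemma: barrier}
If $\rad(\gamma)=3\pi/5$, then $L(\gamma)\geq L_0$.
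\end{lemma}

\begin{proof}
Set $r_0:=3\pi/5$, and take a closed lift $\tilde\gamma$ contained in
$\{r\leq r_0\}\subset B_p$. Set
\[ \lambda:=0.82,\qquad \theta(r):=\frac{\pi}{10}\sin\lambda r .\]
We define three smooth maps from $\{r\leq r_0\}$ to $D_p$ by
\[ F_\pm(r\xi):=(r\pm\theta(r))\,\xi,\qquad F_0(r\xi):=\tfrac56\,r\xi
   \qquad(|\xi|=1). \]
Each of them moves points along rays by at most $\pi/10$.
By (\ref{eq: Lipschitz}) the three images of $\tilde\gamma$ project to loops with
$\rad\geq\pi/2$.
By Lemma \ref{lemma: length bound} they all have length at least $2\pi$.
We will show that every unit tangent vector $T$ of $\{r\leq r_0\}$ satisfies
\begin{equation}\label{eq: three maps}
  18|dF_+T|+18|dF_-T|+|dF_0T|\leq 37-\frac{11}{72}.
\end{equation}
Integration along $\tilde\gamma$ then gives $37\cdot 2\pi\leq(37-11/72)L(\gamma)$,
which is the assertion.

By continuity we may assume $r>0$.
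Write $T=a\nabla r+Y$ with $Y\perp\nabla r$, so that $a^2+|Y|^2=1$. Set
\[ z:=r/r_0\in(0,1],\quad x:=\theta'(r),\quad m:=xs\cot s\theta,\quad
   m_0:=x/\theta=\lambda\cot\lambda r .\]
Note that $\lambda r<\pi/2$ and $0<x\leq 0.26\cos\lambda r$.

We first estimate $\beta:=\max(|u-m|,|m-l|)$.
At $r=r_0$ we have $u-m_0=0.344\ldots$ and $m_0-l=0.345\ldots$.
By (\ref{eq: monotonicity}) both differences lie in $[0,0.346z]$.
Moreover
\[ 0\leq m_0-m=m_0(1-s\theta\cot s\theta)\leq 0.34\,\delta\theta x
   \leq 0.007\cos\lambda r .\]
Thus $\beta\leq 0.346z+0.007\cos\lambda r$.
The function $0.346z+0.032\cos\lambda r$ is increasing in $r$ and is less than $0.35$
at $r=r_0$. Hence
\begin{equation}\label{eq: beta}
  \beta\leq 0.35-0.025\cos\lambda r\leq 0.35(1-x^2)\leq 0.35\sqrt{1-x^2}.
\end{equation}

Let $Y(t)$ be the Jacobi field along the ray which vanishes at the origin and equals $Y$
at the given point, parametrized so that the given point is $t=0$.
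Then $Y'(0)=SY$, so $|Y'(0)-mY|\leq\beta|Y|$ by (\ref{eq: Hessian}).
We have $|dF_\pm T|^2=a^2(1\pm x)^2+|Y(\pm\theta)|^2$. Therefore
\[ 2|dF_\pm T|\leq(1\pm x)+\frac{|dF_\pm T|^2}{1\pm x}
   =(1+a^2)(1\pm x)+\frac{|Y(\pm\theta)|^2}{1\pm x}. \]
Adding these and applying Lemma \ref{lemma: Jacobi}, we obtain
\begin{equation}\label{eq: two maps}
  |dF_+T|+|dF_-T|\leq 2-\Delta|Y|^2,\qquad
  \Delta:=\sn(\theta)^2\left(\delta-\frac{1.04\,\beta^2}{1-x^2}\right).
\end{equation}
By concavity $\theta\geq z\,\theta(r_0)\geq 0.314z$, and $\sn(\theta)\geq 0.995\,\theta$.
So (\ref{eq: beta}) gives
\[ \Delta\geq(0.995\cdot 0.314z)^2\cdot 0.12\geq 0.0117z^2 .\]

Next we consider $F_0$. Set
\[ H(r):=\frac{\sin^2(5r/6)}{\sin^2r}-\frac{25}{36}. \]
The monotonicity stated after (\ref{eq: Hessian}) gives $|dF_0T|^2\leq 25/36+H|Y|^2$.
Hence
\begin{equation}\label{eq: third map}
  |dF_0T|\leq\frac{1+|dF_0T|^2}{2}\leq 1-\frac{11}{72}+\frac H2|Y|^2 .
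\end{equation}
By the product formula for the sine, $H$ is a power series in $r^2$ with non-negative
coefficients and no constant term. Thus
\[ H(r)\leq H(r_0)z^2\leq 0.412z^2\leq 36\Delta .\]
Now (\ref{eq: three maps}) follows from (\ref{eq: two maps}) and (\ref{eq: third map}).
\end{proof}

We prove the second statement of the theorem.
Let $\gamma$ be a loop of length $<A$.

The case $A>\pi/s$ is standard.
We may replace $\gamma$ by an inscribed broken geodesic.
Choose $A'$ with $\max(L(\gamma),\pi/s)<A'<A$, and a point $q$ very close to
$p:=\gamma(0)$ which is not conjugate to $p$ along any geodesic.
The space of paths from $p$ to $q$ is connected, because $M$ is simply connected.
Every geodesic of length $>\pi/s$ has index at least $n-1\geq 2$.
By Morse theory \cite[\S\S 16--17]{Milnor}, the set of paths $[0,1]\to M$ from $p$ to $q$
with energy at most $(A')^2$ is therefore connected.
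Closing these paths by the short geodesic from $q$ to $p$, we get a contraction of
$\gamma$ through loops of length $<A$.

Suppose $A\leq\pi/s$.
By the previous case $\gamma$ can be contracted through loops of length $<L_0$.
Along this contraction $\rad$ is continuous, it ends at $0$, and it never equals
$3\pi/5$ by Lemma \ref{lemma: barrier}.
Hence $\rad(\gamma)<3\pi/5$.
So $\gamma$ has a closed lift in some $D_p$, and Lemma \ref{lemma: contraction}
gives the required contraction.

The first statement now follows by the usual long homotopy argument
(cf.\ \cite{AM-injectivity}).
Suppose $\inj(M)<\conj(M)$.
By Klingenberg's lemma there is a closed geodesic of length $2\,\inj(M)$.
Choose $A$ with $2\,\inj(M)<A<2\,\conj(M)$.
Call a loop $\gamma$ of length $<A$ \emph{liftable} if it is the image under
$\exp_{\gamma(0)}$ of a loop in $\{|v|<\conj(M)\}$ based at the origin.
Such a lift stays in $\{|v|\leq A/2\}$.
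Hence there is $\varepsilon>0$, independent of $\gamma$, such that every loop of length
$<A$ which is $\varepsilon$-close to a liftable loop is liftable.
Constant loops are liftable. By the second statement, all loops of length $<A$ are liftable.
But the lift of a closed geodesic starting at the origin runs along a ray and does not close.
This contradiction proves Theorem \ref{theorem: injectivity radius}.

\section{Proof of Theorem \ref{theorem: sphere}}\label{section: proof of sphere}

If $\diam(M)>\pi/(2s)$, then $M$ is homeomorphic to $S^n$ by the diameter sphere theorem
of Grove and Shiohama \cite{Grove-Shiohama}.
So, by Theorem \ref{theorem: injectivity radius}, we may assume
\begin{equation}\label{eq: almost Blaschke}
  \pi\leq\inj(M)\leq\diam(M)\leq\frac{\pi}{2s}<\pi+0.0127 .
\end{equation}
Under this assumption we prove a horseshoe inequality.
We use Toponogov's theorem in the following form:
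for any $q\in M$ and any unit speed geodesic $\sigma$, the function
$f(t)=\cos(s\,d(q,\sigma(t)))$ satisfies $f''+\delta f\geq 0$ as a distribution.

\begin{lemma}\label{lemma: horseshoe}
Every unit speed geodesic $c:\mathbb{R}\to M$ satisfies
\[ d\bigl(c(-7\pi/10),\,c(7\pi/10)\bigr)<\pi .\]
\end{lemma}

\begin{proof}
Set $t_1:=7\pi/10$ and $\rho(t):=d(c(-t),c(t))$. Suppose $\rho(t_1)\geq\pi$.

\emph{Step 1. We have $3.14\leq\rho\leq 3.155$ on $[\pi/2,t_1]$.}
The upper bound follows from (\ref{eq: almost Blaschke}).
Set $k(a,b):=\cos(s\,d(c(a),c(b)))\geq 0$.
We have $k(a,a+\pi)=\cos s\pi$ and $k(-t_1,t_1)\leq\cos s\pi<0.0063$.
On an interval of length at most $2\pi/5$, a non-negative function with
$f''+\delta f\geq 0$ is bounded by its larger end value divided by $\cos(s\pi/5)>0.95$.
Apply this to $k(-t_1,\cdot)$ on $[\pi-t_1,t_1]$, and then to $k(\cdot,t)$ on
$[-t_1,t-\pi]$.
We get $k(-t,t)<0.007$, and hence $\rho(t)>3.14$.

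\emph{Step 2. Choice of a chord.}
For $t\in[\pi/2,t_1]$ set
\[ z:=\frac{5}{\pi}\left(t-\frac\pi2\right)\in[0,1],\qquad
   b(t):=\pi+0.034\,z(1-z)(2-z). \]
Then
\begin{equation}\label{eq: barrier function}
  -0.055\leq b'\leq 0.11,\qquad -b''\leq 0.52(1-z).
\end{equation}
The function $\rho-b$ is non-negative at both ends.
At $z=1/2$ it is negative by (\ref{eq: almost Blaschke}).
So it has an interior minimum point $t_0$. From now on $z$ means its value at $t_0$.

Let $\sigma:[0,\ell]\to M$ be a unit speed minimal geodesic from $c(-t_0)$ to $c(t_0)$,
and let $r$ be the distance from $c(0)$.
Consider any smooth variation $\sigma_\tau$ of $\sigma=\sigma_{t_0}$ with end points
$c(\pm\tau)$.
Its length $\mathcal{L}(\tau)$ is at least $\rho(\tau)$, with equality at $t_0$.
Hence
\begin{equation}\label{eq: touching}
  (r\circ\sigma)'(\ell)-(r\circ\sigma)'(0)=\mathcal{L}'(t_0)=b'(t_0),\qquad
  \mathcal{L}''(t_0)\geq b''(t_0).
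\end{equation}

We claim that $r<\pi$ along $\sigma$.
By (\ref{eq: barrier function}) and (\ref{eq: touching}), after reversing $c$ and $\sigma$
if necessary, we have $(r\circ\sigma)'(0)\leq 0.03$.
For $0\leq t\leq 2.3$, Toponogov's theorem gives
\[ \cos(s\,r(\sigma(t)))\geq\cos st_0\cos st-0.03>0.15>\cos s\pi .\]
For $t\geq 2.3$ we have $r(\sigma(t))\leq t_0+\ell-2.3<\pi$. This proves the claim.

\emph{Step 3. The second variation.}
The field $Z:=-\nabla\cos r=\sin r\,\nabla r$ is smooth on $\{r<\pi\}$.
By (\ref{eq: Hessian}) we have $\nabla Z=(\cos r)\,\mathrm{Id}+P$ with $P$ symmetric and
\[ 0\leq P\leq (u-l)\sin r\leq\frac{1-\cos r}{2}+0.0032 .\]
Here we used $u-\frac12\cot\frac r2\leq s\cot s\pi<0.0032$, which follows from
(\ref{eq: monotonicity}).

Set $h:=\cos(r\circ\sigma)$ and $q:=\ip{P\sigma'}{\sigma'}=-h''-h$.
Let $X$ be the component of $Z$ normal to $\sigma$. Then $X'=P\sigma'-q\sigma'$, and
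\[ |X|^2=1-h^2-(h')^2,\qquad
   |X'|^2\leq\left(\frac{1-h}{2}+0.0032\right)q-q^2 .\]
The variation $\sigma_\tau(t):=\exp_{\sigma(t)}((\tau-t_0)Z/\sin t_0)$ has end points
$c(\pm\tau)$.
By the second variation formula, (\ref{eq: barrier function}) and (\ref{eq: touching}),
\[ \int_0^\ell\bigl(\delta|X|^2-|X'|^2\bigr)dt
   \leq-\mathcal{L}''(t_0)\sin^2t_0\leq 0.52(1-z). \]
Since $\delta=1/4-0.002$, $|X|\leq 1$, $0\leq q\leq 1.0032$ and $\ell\leq 3.155$,
we conclude that
\begin{equation}\label{eq: upper bound of J}
  J:=\int_0^\ell\left(\frac{1-h^2-(h')^2}{4}-\frac{(1-h)q}{2}+q^2\right)dt
  \leq 0.52(1-z)+0.017 .
\end{equation}

\emph{Step 4. A lower bound on $J$.}
Set
\[ \eta:=-\cos t_0,\quad y:=h+\eta,\quad g:=-y''-y=q-\eta,\quad
   \nu:=y'(0)-y'(\ell). \]
Then $0\leq\eta\leq 0.63z$ and $y(0)=y(\ell)=0$.
By (\ref{eq: touching}) we have $\nu=b'(t_0)\sin t_0\in[-0.055,0.11]$.
Using $\int(y+g)=\nu$ and $\int yg=\int((y')^2-y^2)$, we can rewrite $J$ as
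\begin{equation}\label{eq: expansion of J}
  J=\frac{\ell(1-\eta)^2}{4}+\eta\nu+\int g^2-\frac{1-\eta}{2}\int g
    -\frac14\int\bigl(3y^2-(y')^2\bigr).
\end{equation}

Set $\omega:=\pi/\ell$. By Step 1, $|\omega^2-1|\leq 0.0085$.
Write $y=a\sin\omega t+y_1$ with $y_1$ orthogonal to $\sin\omega t$ in $L^2(0,\ell)$.
Then $g=(\omega^2-1)a\sin\omega t+g_1$, where $g_1:=-y_1''-y_1$ is also orthogonal to
$\sin\omega t$.
Set $G:=\|g_1\|_{L^2}$, so that $\int g^2\geq G^2$.
The sine expansion of $y_1$ shows that
\[ \int(y_1')^2\geq 3\int y_1^2,\qquad
   \|y_1''\|_{L^2}\leq\frac{4\omega^2}{4\omega^2-1}G\leq 1.34\,G .\]
Every function $f$ orthogonal to $\sin\omega t$ satisfies
\[ \left|\int f\right|\leq\sqrt{\ell(1-8/\pi^2)}\,\|f\|_{L^2}\leq 0.774\,\|f\|_{L^2}. \]
Since $\nu=2\omega a-\int y_1''$, we get $|a|\leq(|\nu|+1.04\,G)/1.99$. Therefore
\begin{align*}
  \frac14\int\bigl(3y^2-(y')^2\bigr)&\leq\frac{(3-\omega^2)\ell}{8}\,a^2
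     \leq 0.41\,\nu^2+0.44\,G^2,\\
  \left|\int g\right|&\leq\frac{2|\omega^2-1|}{\omega}|a|+0.774\,G
     \leq 0.01|\nu|+0.79\,G .
\end{align*}
We substitute these into (\ref{eq: expansion of J}) and use
$0.56\,G^2-0.395(1-\eta)G\geq-0.07(1-\eta)^2$. This gives
\begin{align*}
  J&\geq 0.71(1-\eta)^2+\eta\nu-0.005|\nu|-0.41\,\nu^2\\
   &\geq 0.71(1-0.63z)^2-0.035z-0.006 .
\end{align*}
Together with (\ref{eq: upper bound of J}) it implies
\[ 0.28z^2-0.41z+0.167\leq 0 .\]
This is impossible, because the discriminant is negative.
\end{proof}

The rest is the argument of Berger and Abresch--Meyer \cite{AM-sphere}.
Fix $p\in M$.
For a unit vector $\xi\in T_pM$, Lemma \ref{lemma: horseshoe} shows that the points
$\exp_p(\pm\frac{7\pi}{10}\xi)$ are joined by a unique minimal geodesic, which depends
continuously on $\xi$.
Its midpoint $\mu(\xi)$ satisfies $\mu(\xi)=\mu(-\xi)$.
Attach a collar to $D_p$, and extend $\exp_p|_{D_p}$ over the collar by following this
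geodesic from $\exp_p(\frac{7\pi}{10}\xi)$ to $\mu(\xi)$.
The extension descends to a continuous map
\[ f:\mathbb{R}P^n\to M .\]
The added segments have length $<\pi/2$ and start at distance $7\pi/10$ from $p$,
so they miss $p$.
Hence $f^{-1}(p)$ is a single point, near which $f$ is a diffeomorphism.
Since $n$ is odd, $\mathbb{R}P^n$ is orientable and $\deg f=\pm1$.
Thus $f^*$ is injective on cohomology with coefficients in any field.
In particular $H^k(M;\mathbb{F})=0$ for $0<k<n$ if the characteristic of the field
$\mathbb{F}$ is not $2$.

Let $I$ be the set of $k$ with $H^k(M;\mathbb{Z}/2)\neq 0$.
The ring $H^*(M;\mathbb{Z}/2)$ embeds in
$H^*(\mathbb{R}P^n;\mathbb{Z}/2)=(\mathbb{Z}/2)[w]/(w^{n+1})$.
So $I$ is closed under sums not exceeding $n$.
By Poincar\'e duality it is closed under $k\mapsto n-k$.
Suppose that $I$ contains some $k$ with $0<k<n$.
Replacing $k$ by $n-k$ if necessary, we may assume that $k$ is odd.
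Then $Sq^1w^k=w^{k+1}$, so $k+1\in I$ and $n-k-1\in I$.
Hence $n-1\in I$ and $1\in I$, which contradicts $\pi_1(M)=1$.

Therefore $M$ is a simply connected homology sphere, and hence a homotopy sphere.
It is homeomorphic to $S^n$ by Smale \cite{Smale} if $n\geq 5$, and by
Hamilton \cite{Hamilton} if $n=3$.
This proves Theorem \ref{theorem: sphere}.

\begin{thebibliography}{99}

\bibitem{AM-injectivity}
U. Abresch, W.T. Meyer,
Pinching below $\frac14$, injectivity radius, and conjugate radius,
J. Differential Geom. \textbf{40} (1994) 643--691

\bibitem{AM-sphere}
U. Abresch, W.T. Meyer,
A sphere theorem with a pinching constant below $\frac14$,
J. Differential Geom. \textbf{44} (1996) 214--261

\bibitem{AM-survey}
U. Abresch, W.T. Meyer,
Injectivity radius estimates and sphere theorems,
in: Comparison geometry, Math. Sci. Res. Inst. Publ. \textbf{30},
Cambridge University Press, Cambridge (1997) 1--47

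\bibitem{ABB}
S.B. Alexander, I.D. Berg, R.L. Bishop,
The Riemannian obstacle problem,
Illinois J. Math. \textbf{31} (1987) 167--184

\bibitem{Cheeger-Gromoll}
J. Cheeger, D. Gromoll,
On the lower bound for the injectivity radius of $1/4$-pinched Riemannian manifolds,
J. Differential Geom. \textbf{15} (1980) 437--442

\bibitem{Grove-Shiohama}
K. Grove, K. Shiohama,
A generalized sphere theorem,
Ann. of Math. \textbf{106} (1977) 201--211

\bibitem{Hamilton}
R.S. Hamilton,
Three-manifolds with positive Ricci curvature,
J. Differential Geom. \textbf{17} (1982) 255--306

\bibitem{Horn}
R.A. Horn,
On Fenchel's theorem,
Amer. Math. Monthly \textbf{78} (1971) 380--381

\bibitem{Klingenberg-even}
W. Klingenberg,
Contributions to Riemannian geometry in the large,
Ann. of Math. \textbf{69} (1959) 654--666

\bibitem{Klingenberg-odd}
W. Klingenberg,
\"Uber Riemannsche Mannigfaltigkeiten mit positiver Kr\"ummung,
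Comment. Math. Helv. \textbf{35} (1961) 47--54

\bibitem{Klingenberg-Sakai}
W. Klingenberg, T. Sakai,
Injectivity radius estimate for $\frac14$-pinched manifolds,
Arch. Math. \textbf{34} (1980) 371--376

\bibitem{Milnor}
J. Milnor,
Morse theory,
Princeton University Press, Princeton (1963)

\bibitem{Smale}
S. Smale,
Generalized Poincar\'e's conjecture in dimensions greater than four,
Ann. of Math. \textbf{74} (1961) 391--406

\bibitem{collapse-1}
The Klingenberg--Sakai conjecture and uniform positive pinching on $S^2\times S^3$,
preprint (2026), arXiv: 2612.27612

\bibitem{collapse-2}
A counterexample to the Klingenberg--Sakai conjecture,
preprint (2026), arXiv: 2612.28939

\end{thebibliography}

\end{document}
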